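# Stable Singularities of Lagrangian Mean Curvature Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge2$ there is an open set of Lagrangian spheres in $\mathbb C^n$ whose mean curvature flows shrink to a point, with tangent flow a plane of multiplicity two. The spheres become round flat discs, and we find their exact rate of collapse. For $n=2$ this disproves the conjecture that generic singularities are neck pinches or teardrops.

We also prove that teardrop singularities cannot be avoided by choosing generic embedded initial data. In every closed Kähler–Einstein surface, every Hamiltonian isotopy class of closed embedded Lagrangians contains an open set whose flows first become singular at teardrops.

Both proofs control the slow rotation of two nearly flat sheets by the Dirichlet energy of the Lagrangian angle. No symmetry is assumed.

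## 1. Introduction

In a Kähler–Einstein manifold, mean curvature flow preserves the Lagrangian condition [Sm]. The conjectures of Thomas–Yau [TY] and Joyce [J] propose to use this flow (henceforth *LMCF*) to find minimal Lagrangians. Fujihara, Kajigaya and Wood [FKW] recently carried this out under a symmetry assumption. They showed that, for positive Einstein constant, an embedded cohomogeneity-one Lagrangian with exact mean curvature form flows smoothly to a minimal one, provided the group action satisfies a regularity condition.

Without symmetry, singularities occur in every Hamiltonian isotopy class of a Calabi–Yau surface, by work of Neves [N2]. A general theory therefore has to determine which singularities survive perturbation of the initial condition. For surfaces with zero Maslov class, tangent flows are unions of planes [N1], and two cases have been singled out.

- At a *neck pinch*, the tangent flow is a special Lagrangian pair of transverse planes. These were analysed by Lotay–Schulze–Székelyhidi [LSS2], and Székelyhidi [Sz] proved that they occur stably.
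- At a *teardrop*, the tangent flow is a pair of planes meeting along a line. Joyce proposed this mechanism in [J, Conjecture 3.33]. The expected models are the translators of Joyce–Lee–Tsui (see also [JLT, Question 3.4]).

Székelyhidi [Sz, §1] states the "optimistic conjecture" that these are the only generic singularities in dimension two, and leaves open whether teardrops occur. We show that teardrops belong on the list, and that the list is incomplete.

### 1.1. A Main Result

**Theorem 1.1.** *For every $n\ge2$ there is a non-empty $C^2$-open set of Lagrangian immersions $S^n\to\mathbb C^n$ whose flows $L_t$ stay smooth until they shrink to a point $X_0$ at a time $T$. With $\ell(t)=\log\log\frac1{T-t}$, the following hold as $t\to T$.*

1. *The tangent flow at $(X_0,T)$ is unique, and is a plane $P$ of multiplicity two.*
2. *$(L_t-X_0)/\big(2\sqrt{(T-t)\ell(t)}\big)$ converges to the unit disc of $P$ in Hausdorff distance.*
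3. *$\max|A|=(1+o(1))\sqrt{\ell(t)/(T-t)}$. The blow-up limits at points of maximal curvature are products of a grim reaper with $\mathbb R^{n-1}$.*

Thus higher multiplicity cannot be perturbed away in any dimension. Small copies of these spheres lie in flat tori, where they are graded and rational, so the conjecture above fails. The spheres are immersed and are not almost calibrated, and the theorem says nothing about the conjecture restricted to almost calibrated flows.

The examples are Whitney spheres, whose collapse is anticipated in [J]. Savas-Halilaj and Smoczyk [SS] proved collapse, with grim reaper blow-up, for a class of rotationally symmetric Whitney spheres. The iterated logarithm is the rate found by Angenent and Velázquez [AV] for cusps of plane curves.

### 1.2. Embedded Lagrangians in Kähler–Einstein Surfaces

The Joyce–Lee–Tsui translators $\Sigma_\delta\subset\mathbb C^2$ are indexed by the oscillation $\delta\in(0,\pi)$ of their Lagrangian angle.

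**Theorem 1.2.** *Let $N$ be a closed embedded Lagrangian in a closed Kähler–Einstein surface $M$, and let $I\subset(0,\pi)$ be an open interval. There is a Hamiltonian isotopy, supported in an arbitrarily small ball, taking $N$ to a Lagrangian $N'$ with the following property.*

*The flow of every Lagrangian sufficiently $C^\infty$-close to $N'$ has a finite first singular time. At each singular point the tangent flow is unique and consists of two planes meeting along a line, and a translator $\Sigma_\delta$ with $\delta\in I$ arises as a smooth blow-up limit.*

This applies to the Clifford torus in $\mathbb{CP}^2$, whose Hamiltonian deformations are embedded and have exact mean curvature form. So the symmetry in [FKW] cannot be replaced by genericity, even if neck pinches are allowed. We do not claim that the flows remain embedded; by [Sz] they should not be expected to.

### 1.3. Overview of the Proofs

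In both theorems the rescaled flow is close to two planes, on which the angle $\theta$ takes different values. The sheets are joined far from the origin, and the junction makes them rotate over infinitely many scales. The difficulty is to control this rotation.

In Theorem 1.1 the junction is a thin rim along an ellipsoid. The Gaussian weight sees only the closest points of the rim, and these reduce the largest angle between the sheets while hardly changing the smallest. This makes the ellipsoid round and drives all angles to zero together.

For Theorem 1.2 we prove that two planes with different Lagrangian angles persist while the Gaussian area stays near $2$ (Theorem 4.3). We then place a bump far ahead of the tip of $\Sigma_\delta$, away from the line where its sheets are close. By the time the tip arrives, the bump has diffused and reversed the order of the sheets. A conservation law shows that the tip cannot pass smoothly.

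The use of the Liouville primitive and of level sets of $\theta$ comes from [N1]. Separating sheets by functions of $\theta$, and comparing height functions with $\theta$, comes from [LSS1].

### 1.4. Structure of the Paper

Section 2 collects standard tools, and Section 3 proves Theorem 1.1. Section 4 proves the persistence theorem, and Section 5 proves Theorem 1.2. Appendix A identifies the translators that occur.

## 2. Preliminaries on Gaussian integrals

For an immersed $n$-manifold $L$ in Euclidean space, with position vector $X$, put
$$\langle f\rangle=(4\pi)^{-n/2}\int_Lfe^{-|X|^2/4},\qquad \phi=H+\tfrac12X^\perp,\qquad\mathcal L=\Delta-\tfrac12X\cdot\nabla,$$
$$D=\langle|\phi|^2\rangle,\qquad F=\langle|\nabla\theta|^2\rangle .$$
The *Gaussian area* at centre $X_0$ and scale $r$ is $\langle1\rangle$ for $r^{-1}(L-X_0)$. Its supremum is the *entropy*. The operator $\mathcal L$ is symmetric for $\langle\cdot\rangle$, and
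$$\mathcal LX=\phi-X/2.\tag{2.1}$$
On a plane, the solutions of $\mathcal Lu+u/2=0$ with $\langle u^2\rangle<\infty$ are linear.

Let $L$ be closed and $B$ an antisymmetric matrix. The divergence theorem for $h^2e^{-|X|^2/4}X$ and for $he^{-|X|^2/4}BX$ gives (cf. [E])
$$\langle|X|^2h^2\rangle\le C\langle h^2+|\nabla h|^2+h^2|\phi|^2\rangle,\tag{2.2}$$
$$\langle h\,BX\cdot\phi\rangle=-\langle BX\cdot\nabla h\rangle.\tag{2.3}$$

The *rescaled flow* $(L_t-X_0)/\sqrt{t_0-t}$ has normal velocity $\phi$ in the time $\tau=-\log(t_0-t)$. Huisken's formula [H] reads
$$\tfrac d{d\tau}\langle f\rangle=\langle(\partial_\tau-\mathcal L)f\rangle-\langle f|\phi|^2\rangle.\tag{2.4}$$
Let $\rho$ be the backward heat kernel at a point $(X_0,t_0)$ of the flow. Then
$$|u|(X_0,t_0)\le\int_{L_s}|u|\rho+\int_s^{t_0}\!\!\int_{L_t}|(\partial_t-\Delta)u|\rho .\tag{2.5}$$
If $u$ solves the heat equation, then $2\iint|\nabla u|^2\rho\le\int_{L_s}u^2\rho$. In $\mathbb C^n$ this applies to the coordinates and to $\theta$, and $H=J\nabla\theta$.

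We use two regularity results, both valid also in Riemannian manifolds at small scales.

- *White's theorem* [W]. There are $\varepsilon_0,C$ such that, if the Gaussian areas at scales at most $r$ are at most $1+\varepsilon_0$ throughout a parabolic ball of radius $r$, then $|A|\le C/r$ at its centre.
- *Pseudolocality* [CY, Theorem 7.5]. If a flow without boundary in $B(X_0,r)$ is initially a graph through $X_0$ with $|A|\le1/r$, then $|A|\le C/r$ in $B(X_0,r/C)$ for a time $r^2/C^2$.

Standard facts on currents and varifolds are taken from [Si].

## 3. Collapse of Whitney spheres

Write $z=x+iy\in\mathbb C^n$, and measure $\theta$ with $\Omega=i\,dz_1\wedge\dots\wedge dz_n$. The *horizontal* plane $\{y=0\}$ then has angle $\pm\pi/2$, according to its orientation. A primitive $\beta$ of $y\cdot dx$ can be chosen along the flow so that
$$(\partial_t-\Delta)\beta=\theta-\textstyle\sum_k\nabla x_k\cdot\nabla y_k.\tag{3.1}$$

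### 3.1. Saucers

Let $Q$ be a symmetric matrix with eigenvalues $0<\lambda_1\le\dots\le\lambda_n$, and put $a=\sqrt{2/\lambda_n}$. We call $Q$ *pinched* if $\lambda_n\le4\lambda_1$. In this section $o(1)$ refers to $a\to\infty$, and constants depend only on $n$.

**Definition 3.1.** An immersed Lagrangian sphere, with entropy at most $5/2$ and $\operatorname{osc}\theta<\pi+\frac1{10}$, is a *saucer with matrix $Q$* if the functions
$$W=y-\theta Qx,\qquad V=\beta-\theta(\tfrac12x\cdot Qx-1)$$
satisfy the following.

- **(S1)** Everywhere, $|x|<3a$, $|A|<2a$, $|W|<a^{-3/2}$ and $|V|<a^{-1/2}$.
- **(S2)** Over $\{|x|\le a/2\}$ the sphere consists of two graphs through $0$, tangent there to $y=\pm\frac\pi2Qx$. On them $|\theta\mp\frac\pi2|<\frac1{10}$, $|A|<a^{-20}$ and $|V|<a^{-1}$.

On a saucer $|\theta|<2$, and $|W|\le Ca^{-3}$ on the two central graphs.

**Example 3.2.** Let $Q=2a^{-2}\mathrm{Id}$ and
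$$L^a=\{x+i\psi Qx:\ |x|^2=a^2+4\log\cos\psi,\ |\psi|<\pi/2\}.$$
This is a rotationally symmetric Lagrangian sphere with one double point. Its profile $\gamma=|x|(1+2i\psi/a^2)$ has unit tangent $ie^{i\psi}+O(a^{-2})$. So $\theta=\psi+O(a^{-2})$ for a suitable orientation, and $W=O(a^{-3})$.

With $G=\frac12x\cdot Qx-1=4a^{-2}\log\cos\psi$ we have $d\beta=\psi\,dG$. Hence $\beta=\psi G-\int_0^\psi G$ and $V=O(a^{-2})$. The curvature is at most $(\frac12+o(1))a$, and it is exponentially small for $|x|\le a/2$.

The entropy is $2+o(1)$. Indeed, at scales much larger than $1/a$ the sphere consists of two graphs of small slope, up to negligible volume. At scales $O(1/a)$ it converges to at most two planes, or to a grim reaper times $\mathbb R^{n-1}$, which has entropy $2$. So $L^a$ is a saucer for large $a$.

### 3.2. One step of the flow

The *rim* is the set $\{|\theta|\le\pi/4\}$.

**Proposition 3.3.** *Let $L_{-1}$ be a saucer with pinched matrix $Q$ and $a$ large. Then the flow is smooth on $[-1,-\frac1{400}]$, with $|A|\le Ca$. With $G=\frac12x\cdot Qx+t$, the following hold.*

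1. *On $L_t$ we have $|y|\le C/a$ and $G\le o(1)$.*
2. *Over $\{|x|\le a/30\}$, $L_t$ consists of two graphs, $Ca^{-18}$-close in $C^1$ to $y=\pm\frac\pi2Qx$.*
3. *At rim points $G=o(1)$, and at scale $1/a$ the submanifold is $o(1)$-close to the product of $\mathbb R^{n-1}$ with a grim reaper of width $\pi|Qx|$. Above every boundary point of the projection of $L_t$ to $\mathbb R^n$ lies a point with $\theta=o(1)$.*
4. *After a unitary affine change of coordinates within $Ca^{-16}$ of the identity, and a dilation by $20+O(1/a)$, $L_{-1/400}$ is a saucer with matrix $Q+O(a^{-18})$.*

The closeness in (3) is in $C^1$. It is smooth at any time preceded by an interval of length $a^{-2}$ on which $|A|\le Ca$.

*Proof.* We work up to the first singular time, and the estimates will show that it exceeds $-\frac1{400}$.

**1. Propagate $W$ and $V$.** Put $V=\beta-\theta G$. The bounds $|x|\le3a$, $|y|\le C/a$ and $|\theta|<2$ are preserved. By (3.1),
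$$|(\partial_t-\Delta)W|\le Ca^{-2}|\nabla\theta|,\qquad|(\partial_t-\Delta)V|\le C(|\nabla y|+a^{-1}|\nabla\theta|+a^{-2}).$$
Since $\iint|\nabla\theta|^2\rho\le C$ and $\iint|\nabla y|^2\rho\le Ca^{-2}$, (2.5) gives
$$|W|\le\int_{L_{-1}}|W|\rho+Ca^{-2},\qquad|V|\le\int_{L_{-1}}|V|\rho+Ca^{-1}.\tag{3.2}$$
In particular $aW=o(1)$ and $V=o(1)$.

**2. Identify the limits at scale $1/a$.** Take a sequence with $a\to\infty$, arbitrary times, and points $x_0\in\mathbb R^n$ with $a/40\le|x_0|\le4a$. After a rotation, $aQx_0\to\mu e_1$ with $c\le\mu\le C$. On compact subsets of $a(L_t-x_0)$ we then have $y=\mu\theta e_1+o(1)$.

A subsequence converges to an integral cycle supported in $\{y_2=\dots=y_n=0,\ |y_1|\le2\mu\}$. The form $\operatorname{Re}(e^{-iy_1/\mu}\Omega)$ has comass one, and restricts to $1-o(1)$ times the volume form. Thus the volume measures converge, and the tangent planes of the limit are Lagrangian with angle $y_1/\mu$.

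A Lagrangian plane in $\mathbb C\times\mathbb R^{n-1}$ is determined by its angle. So the limit is tangent to a smooth foliation of codimension one. Locally it is the boundary of an integer-valued function which is constant on leaves, so it is a sum of leaves. The leaves contained in the slab are the planes $y_1=\pm\mu\pi/2$ and the grim reapers $x_1=\mu\log\cos(y_1/\mu)+\text{const}$.

The entropy bound allows one grim reaper or at most two planes. The projection to $\mathbb R^n$ has degree zero, so in the latter case each plane occurs once, or neither occurs.

All these limits have Gaussian area at most $1+\varepsilon_0/2$ at a small fixed scale $s$. By White's theorem, $|A|\le Ca$ for $|x|\ge a/30$ and $t\ge-1+2s^2a^{-2}$. For small $s$, the initial curvature bound covers the earlier times. The convergence therefore holds in the sense stated after the proposition.

**3. Locate the rim.** Suppose that the limit is a grim reaper. Then two nearby points, with $\theta=0$ and $\theta=\pi/4$, are joined by a path of length $O(1/a)$. Along it $\beta$ and $G$ vary by $O(a^{-2})$. Since $\beta-\theta G=o(1)$, we obtain $G=o(1)$. So where $|x|\ge a/30$ and $G$ is bounded away from zero, the tangent plane tends to the horizontal.

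This applies for $a/30\le|x|\le a/21$. Hence the cylinder $|x|=a/21$ remains transverse to $L_t$, and the part of $L_t$ inside it remains a union of two discs.

At a maximum point of $G$ the tangent plane is orthogonal to $Qx$, so $G=o(1)$ there. This proves (1). Above a boundary point of the projection, the tangent plane contains a vertical vector, so in the limit the point is the tip of a grim reaper. This proves (3), once (2) is known.

**4. Estimate the central discs.** Pseudolocality, applied to each disc separately, gives $|A|\le C/a$ for $|x|\le a/24$. There
$$(\partial_t-\Delta)|A|^2\le-2|\nabla A|^2+Ca^{-2}|A|^2.$$
Cut off between $a/26$ and $a/24$, and apply the monotonicity formula on each disc. This gives
$$|A|^2\le(1+o(1))a^{-40}+Ce^{-ca^2}\qquad(|x|\le a/28).\tag{3.3}$$
The discs therefore move by $O(a^{-20})$, and (2) follows.

**5. Recentre.** Let $t=-\frac1{400}$. The two graphs meet at a single point, at distance $O(a^{-16})$ from $0$. Take it as the new origin. As the new horizontal plane, take the midpoint of their tangent planes in the Lagrangian Grassmannian. These planes are then $y=\pm\frac\pi2Q'x$ with $Q'=Q+O(a^{-18})$.

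By (1) and pinching, $|x|\le(1+o(1))a/10$ on $L_t$. So the kernel in (3.2) has exponentially small mass outside the graphs of (S2). Hence $|W|\le Ca^{-2}$ and $|V|\le Ca^{-1}$ on all of $L_t$.

Add a constant to $\beta$ and choose $T'$ so that $\beta=\theta(t-T')$ at both preimages of the new origin. Both adjustments are $O(1/a)$. Now dilate by $(T'-t)^{-1/2}$.

The bounds on $x$, $W$ and $V$ in (S1) hold for large $a$. Before the dilation, each grim reaper has curvature at most $1/|Qx|\le(20+o(1))a$, which gives the curvature bound in (S1). The curvature bound in (S2) follows from (3.3) and the dilation. Finally, $dV=W\cdot dx-(\frac12x\cdot Q'x-1)d\theta$ gives $V=O(a^{-2})$ on the new central graphs. $\square$

### 3.3. Drift of the matrix

Iterating Proposition 3.3 gives times $t_k$, centres $X_k$, scales $r_k$ and matrices $Q_k$, such that $r_k^{-1}(L_{t_k}-X_k)$ is a saucer in suitable unitary coordinates. Put $T_k=t_k+r_k^2$ and $\sigma_k=\frac1n\operatorname{tr}Q_k$.

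Suppose that $Q_k$ is pinched and $a_k\ge a_0/2$ for all $k<K$, with $a_0$ large. Summing geometric series gives
$$|X_K-X_k|\le Ca_k^{-16}r_k,\qquad|T_K-T_k|\le Ca_k^{-1}r_k^2.$$
Consider the rescaled flow about $(X_K,T_K)$, and let $\tau_k$ correspond to $t_k$. Put $F_0=\langle|\nabla\theta|^2\mathbf 1_{\rm rim}\rangle$. On $[\tau_k,\tau_{k+1}]$, with $a=a_k$ and $Q=Q_k$, Proposition 3.3 gives:

- **(a)** $|X|\le Ca$ and $|y|\le C/a$. In $B(0,a/40)$ the slice consists of two graphs, $Ca^{-16}$-close in $C^1$ to $y=\pm\frac\pi2Qx$.
- **(b)** If $k\ge1$, then $x\cdot Qx=2+o(1)$ and $ca\le|\nabla\theta|\le Ca$ on the rim.
- **(c)** If $k\ge1$, then $F_0=\exp(-(1+o(1))a^2/4)$.

The lower bound in (c) comes from the grim reaper above the last point of the projection on a ray in the $\lambda_n$-eigenspace.

By (a), in the $k$-th coordinates,
$$\langle1\rangle=2+O(a^{-16}),\quad\langle\theta\rangle=O(a^{-16}),\quad\langle\theta^2\rangle=\tfrac{\pi^2}2+\pi^2n\sigma_k+O(a^{-4}).$$
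Apply (2.4) to $1$ and to $\theta$. The first gives
$$\int_{\tau_k}^{\tau_l}D\le C(a_k^{-16}+a_l^{-16}).\tag{3.4}$$
The second shows that the normalisations of $\theta$ at steps $k$ and $l$ differ by at most a multiple of this. Applying (2.4) to $\theta^2$ then gives
$$2\int_{\tau_k}^{\tau_l}F=\pi^2n(\sigma_k-\sigma_l)+O(a_k^{-4}+a_l^{-4}).\tag{3.5}$$
In particular, $\sigma_l\le(1+Ca_k^{-2})\sigma_k$ for $k<l\le K$.

**Lemma 3.4.** *Let $1\le k<l\le K$, and suppose that $\sigma_m\ge\sigma_k/3$ for $k\le m\le l$.*

1. *$|\sigma_l-\sigma_k|\le C\int_{\tau_k}^{\tau_l}F_0+Ca_k^{-4}$.*
2. *Fix $\eta>0$. If $\lambda_1(Q_m)\le(1-\eta)\lambda_n(Q_m)$ for $k\le m<l$, then $\lambda_1(Q_l)-\lambda_1(Q_k)=o(\sigma_k)$.*

*Proof.* Let $\zeta(\theta)$ be a cutoff equal to $0$ for $\theta\le-\pi/8$ and to $1$ for $\theta\ge\pi/8$. Put $\chi=\zeta^2$ and $\Phi=\langle\chi X\otimes X\rangle$. Let $P_+$ be the span of the top $n$ eigenvectors of $\Phi$, with orthogonal projection $\Pi$, and put $Y=\Pi^\perp X$. Define $P_-$ in the same way from $\zeta(-\theta)$.

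By (a), $\Phi=2\Pi+O(a^{-16})$ and $|Y|\le C/a$. The principal angles between $P_+$ and $P_-$ are $\pi\lambda_i+O(a^{-6})$.

We first show that
$$E:=\langle\chi|Y|^2\rangle\le C(F_0+D).\tag{3.6}$$
Testing (2.1) with $\chi Y$ and using (2.2) gives
$$\langle|\nabla(\zeta Y)|^2+|X|^2|\zeta Y|^2\rangle\le C(E+F_0+D).$$
Suppose that $F_0+D=o(E)$ along a sequence with $a\to\infty$. By this bound and (a), $\zeta Y/\sqrt E$ subconverges strongly in weighted $L^2$ to a non-zero solution of $\mathcal Lu+u/2=0$ on a plane. This solution is linear. It is also orthogonal to all linear functions, since $\langle\chi\,\Pi X\otimes Y\rangle=0$. The contradiction proves (3.6).

Let $e\in P_+$ be a unit vector, and put $\xi=X\cdot e$. We have $(\partial_\tau-\mathcal L)X=X/2$ and $(\partial_\tau-\mathcal L)\chi=-\chi''|\nabla\theta|^2$. So (2.4), (2.1) and one integration by parts give
$$\Pi^\perp\dot\Phi e=2\langle\chi(\phi\cdot e)Y\rangle-\langle\chi\xi Y|\phi|^2\rangle-2\langle\xi\,\nabla\chi\cdot\nabla Y\rangle-\langle\xi Y\chi''|\nabla\theta|^2\rangle .$$
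The last two terms are supported on the rim, where $|\nabla Y|\le C\le C|\nabla\theta|/a$. Differentiating $\Phi\Pi=\Pi\Phi$ shows that $\Pi^\perp\dot\Phi e=2\dot\Pi e+O(a^{-16}|\dot\Pi|)$. With (3.6) we obtain
$$|\dot\Pi|\le C(F_0+D),\tag{3.7}$$
$$|\dot\Pi e|\le Ca^{-1}\langle|X\cdot e|\,|\nabla\theta|^2\mathbf 1_{\rm rim}\rangle+Ca^{-1}F_0+CaD.\tag{3.8}$$
The same holds for $P_-$. Statement (1) follows from (3.7) and (3.4).

For (2), the smallest principal angle is Lipschitz in $\tau$. Its derivative is at most $\sum_\pm|\dot\Pi_\pm e_\pm|$ in absolute value, where $e_\pm\in P_\pm$ realise it. Each $e_\pm$ is $O(a^{-2})$-close to a horizontal unit vector $e_0$ with $|Qe_0|\le(1+o(1))\lambda_1$.

Split $\mathbb R^n$ into the eigenspaces of $Q$ above and below $(1-\eta/2)\lambda_n$. The upper component of $e_0$ is $o(1)$. Fix $\kappa>0$. At a rim point with $|x|^2\le(1+\kappa)a^2$, (b) gives
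$$\lambda_n|x|^2-x\cdot Qx\le(\kappa+o(1))\lambda_na^2.$$
So the lower component of $x$, and hence $|X\cdot e_\pm|$, is at most $(C\sqrt{\kappa/\eta}+o(1))a$. By (c), the other rim points contribute $o(F_0)$ to (3.8).

Since $\kappa$ is arbitrary, the smallest angle changes at rate $o(F_0)+O(aD)$. Integrate, using (3.4) and the bound $\int F_0\le C\sigma_k$ from (3.5). $\square$

### 3.4. Proof of Theorem 1.1

Fix $a_0$ large. Every Lagrangian sufficiently $C^2$-close to $L^{a_0}$ is a saucer after recentring as in Step 5, with $Q_0$ as close to $2a_0^{-2}\mathrm{Id}$ as we wish. Put $\varrho_k=\lambda_1(Q_k)/\sigma_k\le1$.

**Claim 1.** *Fix $0<\eta\le\frac1{10n}$. If $j\ge1$, $a_j$ is large and $\varrho_j\ge1-\eta$, then $\varrho_K\ge1-2\eta$ at every later step $K$.*

Otherwise let $k<K$ be the last index with $\varrho_k\ge1-\eta$. Single steps change $\varrho$ by $o(1)$, so Lemma 3.4(2) applies from $k$ onwards, with $\eta/2$. Let $l$ be the first index with $\sigma_l\le\sigma_k/2$, or $l=K$ if there is none. Then
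$$\lambda_1(Q_l)\ge(1-\eta-o(1))\sigma_k.$$
Since $\lambda_1\le\sigma$, the first alternative is impossible. In the second, (3.5) gives $\varrho_K\ge1-\eta-o(1)$, a contradiction. This proves the claim.

With $\eta=\frac1{10n}$, Claim 1 and (3.5) show that $Q_K$ is pinched and $a_K\ge a_0/2$. So the iteration never stops. Since $a_kr_k\to0$, the flow shrinks to a point at $T=\lim T_k$. We now rescale about this point, and the estimates above remain valid.

**Claim 2.** *We have $a_k\to\infty$, $\varrho_k\to1$ and $a_k^2=(4+o(1))\log\tau_k$.*

By (3.5), $\int F_0<\infty$. So $\liminf\sigma_k=0$ by (c), and (3.5) then gives $\sigma_k\to0$.

Fix $\eta$, and consider a late interval over which $\sigma$ halves. If $\varrho<1-\eta$ throughout, Lemma 3.4(2) shows that $\lambda_1$ is almost constant, and it would end above $\sigma$. So $\varrho\ge1-\eta$ somewhere, and Claim 1 gives $\varrho_k\to1$.

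Finally, divide the steps into consecutive blocks over which $\sigma$ drops by the factor $1-\eta$. On each late block, (3.5) and Lemma 3.4(1) give $c\eta a^{-2}\le\int F_0\le Ca^{-2}$. By (c), the block has length $\exp((1+O(\eta))a^2/4)$. Only $O(\eta^{-1}\log a)$ blocks precede it. So $\log\tau=(1+O(\eta))a^2/4$, which proves the claim.

By (3.7) the planes $P_\pm$ converge, and their limits agree since $Q_k\to0$. This proves (1). By Proposition 3.3, the projection of the rescaled slice contains $0$ and has its boundary in $\{|x|=(1+o(1))a\}$. This gives (2). On the rim $1/|Qx|=(1+o(1))a/2$, and Step 2 gives (3). $\square$

## 4. Persistence of a pair of planes

Let $M$ be a closed Kähler–Einstein surface, isometrically embedded in a Euclidean space. Locally we measure $\theta$ with a unit section of the canonical bundle. Then $H-J\nabla\theta$ and $(\partial_t-\Delta)\theta$ are bounded in terms of $M$ and this section.

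A *graded sequence* consists of closed flows $L^j_t$ in $M$ with uniformly bounded area ratios, points $X_j\to X_\infty$, times $t_j$, and scales $0<s_j\le r_j\to0$. We require that for $t_j-r_j^2\le t\le t_j-s_j^2$ the flows are smooth and $\theta$ has a uniformly bounded real lift in $B(X_j,R_j)$, where $R_j\to0$ and $R_j/r_j\to\infty$. Write
$$L^j[r]=r^{-1}(L^j_{t_j-r^2}-X_j).$$

We parametrise the rescaled flow by $\tau\in[0,\tau_j]$, starting at the scale $r_j$, and multiply $\theta$ by a cutoff at radius $R_j$. Put $\epsilon=Cr_jR_j^{-1}e^{-\tau/2}$. The normal velocity is then $\phi+O(\epsilon)$, and
$$|\nabla\theta|\le|H|+\epsilon,\qquad|(\partial_\tau-\mathcal L)\theta|\le\epsilon(1+|H|).$$
Also $H=J\nabla\theta+O(\epsilon)$ for $|X|\le1/\epsilon$. Thus (2.4) gives
$$\tfrac d{d\tau}\langle1\rangle\le-\tfrac12D+C\epsilon^2,\qquad\big|\tfrac d{d\tau}\langle\theta\rangle\big|+\big|\tfrac d{d\tau}\langle\theta^2\rangle+2F\big|\le C(D+\epsilon).\tag{4.1}$$

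Slices *converge to graded planes* $(P_k,\theta_k)$ if $\int f(X,\theta)\to\sum_k\int_{P_k}f(X,\theta_k)$ for all compactly supported continuous $f$. Here $P_k\subset T_{X_\infty}M$ is a Lagrangian plane through $0$ with angle $\theta_k$.

**Lemma 4.1.** *A sequence of slices with $D\to0$ subconverges to finitely many graded planes.*

*Proof.* Extend the complex structure of $T_{X_\infty}M$ by zero to an antisymmetric matrix $J_0$. By the Lagrangian condition and (2.3),
$$F=-\langle\nabla\theta\cdot J_0H\rangle+o(1)=\tfrac12\langle\nabla\theta\cdot J_0X\rangle+o(1)=o(1).$$
Hence $\langle|H|^2+|X^\perp|^2\rangle\to0$.

The rest is the argument of [N1, Proposition 5.1]. By the coarea formula, for almost all $c<c'$ the sets $\{c<\theta<c'\}$ subconverge to stationary integral cones. Each non-zero cone has Gaussian area at least one, so only finitely many angles occur. Each angle carries a special Lagrangian cone in $\mathbb C^2$, which is a union of planes. $\square$

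The key estimate says that $\langle X\otimes\phi\rangle$ is small compared with $F$. Put
$$\widetilde D=\langle(1+|X|^2)|\phi|^2\rangle+\epsilon^2.$$

**Proposition 4.2.** *Let a sequence of slices converge to two graded planes with $\theta_1\ne\theta_2$. If $\nu\to0$, $F\le\nu$ and $\widetilde D=o(\nu)$, then $\langle X\otimes\phi\rangle=o(\nu)$.*

*Proof.* Choose cutoffs $\chi_k(\theta)$ with $\chi_1+\chi_2=1$ and $\chi_k=1$ near $\theta_k$. Choose cutoffs $\zeta_k(\theta)$ equal to $1$ on $\operatorname{supp}\chi_k$ and to $0$ near the other angle. Let $\widehat P_k$ be the linear plane minimising $E_k=\langle\zeta_k^2d_k^2\rangle$, where $d_k=|Y_k|$ and $Y_k$ is the component of $X$ normal to $\widehat P_k$. Then $\widehat P_k\to P_k$, and $\bar\nu:=\nu+E_1+E_2\to0$. We often omit $k$.

**1. A truncated estimate.** Let $0<\kappa\le1$ and $g=\min(d,\kappa)$. Test (2.1) with $\zeta^2gY/d$, using $|\nabla Y|\le\sqrt2$. Then apply (2.2) to $\zeta g$. This gives
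$$\big\langle\zeta^2(\mathbf 1_{d<\kappa}|\nabla Y|^2+|X|^2g^2)\big\rangle\le C\big(\langle\zeta^2gd\rangle+\sqrt{\nu\langle\zeta^2g^2\rangle}+\kappa^2F+D\big).\tag{4.2}$$
The right side is $O(\bar\nu)$. Taking $\kappa=1$ and adding the region $d\ge1$, we find $\langle\zeta^2|\nabla Y|^2\rangle\le C\bar\nu$.

**2. The functions $u=\zeta Y/\sqrt{\bar\nu}$ tend to zero in $L^2_{\rm loc}$.** They are bounded in $W^{1,2}_{\rm loc}$. Locally $|u|\le C\bar\nu^{-1/2}$, so $\int|H||u|^2$ is bounded. The Michael–Simon inequality, applied to $|u|^2$, then bounds them in $L^4_{\rm loc}$.

Pass to a limiting Young measure. Consider a component $u^i$ and a level $c>0$. For almost every $c$, the coarea formula gives a subsequence along which $\{\pm u^i>c\}$ has locally bounded first variation. By Allard's compactness theorem its limit is integral. This limit is bounded by the plane $P_k$ with multiplicity one, so its density is $0$ or $1$. The Young measure is therefore a Dirac mass at almost every point, and $u$ converges strongly in $L^2_{\rm loc}$ to a function $u_\infty$ on $P_k$.

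Test (2.1) with $\zeta f$, where $f$ is a compactly supported ambient function, and integrate by parts twice. The terms containing $\nabla\zeta$ are $o(\sqrt F)$, since the measure of $\{\zeta'(\theta)\ne0\}$ tends to zero. Hence $\mathcal Lu_\infty+u_\infty/2=0$, so $u_\infty$ is linear. The choice of $\widehat P_k$ makes it orthogonal to linear functions. Thus $u_\infty=0$.

**3. Improve the estimate.** For $\kappa=1$, Step 2 and (4.2) give $\langle\zeta^2(1+|X|)g^2\rangle=o(\bar\nu)$, and $gd\le(1+|X|)g^2$. So for every fixed $\kappa$, the right side of (4.2) is at most $C\kappa^2F+o(\bar\nu)$. Taking $\kappa=1$ gives $E_k\le CF+o(\bar\nu)$, and hence $\bar\nu\le C\nu$.

Let $d_0=\min(d_1,d_2,1)$, so that $\langle d_0^2\rangle=o(\nu)$. By (2.2),
$$\langle|X|^2(d_0-\kappa)_+^2\rangle\le C\kappa^{-2}\langle d_0^2\rangle+CD=o(\nu).$$
Combining this with (4.2) and letting $\kappa\to0$ gives
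$$\langle|X|^2d_0^2\rangle=o(\nu).\tag{4.3}$$

**4. The energy $F$ concentrates where both planes are close.** We claim that
$$\langle|\nabla\theta|^2\mathbf 1_{\max(d_1,d_2)>2}\rangle=o(\nu).\tag{4.4}$$
Recall that $|\nabla\theta|\le|\phi|+|X^\perp|+\epsilon$. The region $d_0\ge\frac12$ is handled by (4.3).

By symmetry it remains to treat $\{d_1>2,\ d_2<\frac12\}$. Take a cutoff $\xi$ with bounded gradient, equal to $1$ there and supported in $\{d_1\ge1\ge d_2\}$. Testing (2.1) with $|X|^2\xi^2Y_2$ gives
$$\langle|X|^2\xi^2|\nabla Y_2|^2\rangle\le C\langle|X|^2d_0^2\rangle+C\widetilde D=o(\nu).$$
Since $|X^\perp|\le d_2+C|X||\nabla Y_2|$, (4.4) follows.

**5. Subtract rotations.** Fix a matrix $S$. Choose principal orthonormal bases $e^k_1,e^k_2$ of $\widehat P_k$, with principal angles $\alpha_1\le\alpha_2$. Let $B_k$ be the antisymmetric matrix with zero block on $\widehat P_k^\perp$ such that $S-B_k$ preserves both $\mathbb Re^k_1$ and $\widehat P_k$.

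The matrix $B_k$ depends smoothly on the basis, and $B_ke_1^k$ depends only on $e_1^k$. So $|(B_1-B_2)e^1_i|\le C\alpha_i$, and consequently
$$|(B_1-B_2)X|\le C(d_1+d_2).$$
By (2.3),
$$\langle SX\cdot\phi\rangle=\sum_k\langle\chi_k(S-B_k)X\cdot\phi\rangle-\langle\nabla\chi_1\cdot(B_1-B_2)X\rangle .$$
The normal part of $(S-B_k)X$ is at most $C(d_k+|X||\nabla Y_k|)$. The sum is therefore $O\big(\sqrt{\nu\widetilde D}\big)=o(\nu)$.

In the last term $\zeta_1=\zeta_2=1$. Where $\max(d_1,d_2)\le2$, it is $o(\nu)$ by Step 3 and Cauchy–Schwarz. Elsewhere it is $o(\nu)$ by (4.4) and $E_k\le C\nu$. $\square$

**Theorem 4.3.** *Suppose that $L^j[r_j]$ converges to two graded planes $(P_k,\theta_k)$ with $\theta_1\ne\theta_2$, and that $L^j[s_j]$ has Gaussian area at least $2-o(1)$. Then $\int_0^{\tau_j}(D+F)\to0$.*

*Moreover, every limit of $L^j[s_j]$ consists of two graded planes $(P_k',\theta_k)$, whose projections satisfy $\Pi_1'+\Pi_2'=\Pi_1+\Pi_2$. In particular $P_1'\cap P_2'=P_1\cap P_2$. If this intersection is a line, then $P_k'=P_k$.*

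*Proof.* By (4.1), $\int D\to0$ and $\int F\le C$. Also $\langle1\rangle\to2$ and $\langle\theta\rangle\to\theta_1+\theta_2$, uniformly in $\tau$.

For smooth compactly supported $f$ we have $|\frac d{d\tau}\langle f(X,\theta)\rangle|\le C(1+D)$. Every time is within $o(1)$ either of $0$ or of a time with $D=o(1)$. By Lemma 4.1, every sequence of slices therefore subconverges to two graded planes.

The sum $\Pi_1+\Pi_2$ determines the principal angles, and $\theta_2-\theta_1\equiv\pm\alpha_1\pm\alpha_2\pmod\pi$. So once $\Pi_1+\Pi_2$ and $\theta_1+\theta_2$ are fixed, the possible values of $\theta_1^2+\theta_2^2$ are discrete. Choose $c<\frac12(\theta_1-\theta_2)^2$ smaller than the distance to the other values. Let $\tau_j^*$ be the first time at which $|\langle\theta^2\rangle-\theta_1^2-\theta_2^2|=c$, or $\tau_j$ if there is none. Limits of slices in $[0,\tau_j^*]$ then have distinct angles.

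The matrix $\Phi=\langle X\otimes X\rangle$ satisfies
$$\dot\Phi=\langle X\otimes\phi+\phi\otimes X\rangle-\langle|\phi|^2X\otimes X\rangle+O(\epsilon+D).\tag{4.5}$$
Its trace tends to $8$ at both ends of $[0,\tau_j^*]$. Moreover $\langle X\cdot\phi\rangle^2\le D\langle|X^\perp|^2\rangle\le CD(D+F+\epsilon)$. Integrating the trace of (4.5) gives $\int_0^{\tau_j^*}\widetilde D\to0$.

For each $\eta>0$ there is $C_\eta$ such that, for large $j$,
$$|\langle X\otimes\phi\rangle|\le\eta F+C_\eta\widetilde D\quad\text{on }[0,\tau_j^*].$$
Otherwise we find slices violating this with $C_\eta=i\to\infty$. Since the left side is at most $C\widetilde D^{1/2}$, the numbers $\nu=F+i\widetilde D$ tend to zero. This contradicts Proposition 4.2.

As $\int F\le C$, (4.5) now gives $\Phi(\tau_j^*)-\Phi(0)\to0$. On a pair of planes, $\Phi=2(\Pi_1+\Pi_2)$. By the choice of $c$, we have $\tau_j^*=\tau_j$ for large $j$, and the limiting angles are unchanged. Then (4.1) gives $\int F\to0$.

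Finally, $P_1\cap P_2$ is the eigenspace of $\Pi_1+\Pi_2$ for the eigenvalue $2$. A Lagrangian plane containing a given line is determined by its angle. $\square$

## 5. Teardrop singularities in Kähler–Einstein surfaces

### 5.1. Translators as blow-up limits

Write $z_2=q+ip$, with coordinate vectors $e_q,e_p$. We use the description of $\Sigma_\delta$ from [CL]. Let $w(v)\in\mathbb C$ be the self-expanding curve with
$$w'=e^{i\theta},\quad\theta'=\kappa,\quad w=(s+i\kappa)e^{i\theta},\quad w(0)=ib,\quad\theta(0)=0,$$
where $s$ is real and $b>0$. Then $s'=1+\kappa^2$, $\kappa'=-s\kappa$ and $\kappa=be^{(b^2-|w|^2)/2}$. The angle increases from $-\delta/2$ to $\delta/2$, where
$$\frac\delta2=\int_0^1\frac{dk}{\sqrt{1-k^2-2b^{-2}\log k}}.$$
So $\delta$ increases from $0$ to $\pi$ with $b$. The surface
$$\Sigma=\Sigma_\delta=\Big\{\Big(uw(v),\ \tfrac12(|w(v)|^2-u^2)-i\theta(v)\Big):(u,v)\in\mathbb R^2\Big\}$$
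is an embedded Lagrangian with angle $\theta=-p$. Hence $H=e_q^\perp$, and $\Sigma_t=\Sigma+te_q$ is a flow. The following facts are read off from the formula.

- The curvature satisfies $|A|\le C(1+|X|)^{-1/2}$.
- The function $q$ has exactly one critical point, the *tip*, and it is nondegenerate.
- As $q\to\infty$, the two sheets approach translates of $P_\pm=e^{\pm i\delta/2}\mathbb R\times\mathbb R$ exponentially.
- As $q\to-\infty$, at scale $\sqrt{2|q|}$ the surface approaches the self-expander $\Gamma\times\mathbb R$, where $\Gamma=w\cup(-w)$.

The blow-down of $\Sigma_t$ and the initial cone of $\Gamma\times\mathbb R$ are both $P_+\cup P_-$. By the monotonicity formula, all Gaussian areas of $\Sigma$ and of $\Gamma\times\mathbb R$ are strictly less than $2$.

By Lemma 4.1, tangent flows of graded flows are unions of planes. So are the blow-downs of their smooth ancient limits. Hence singular points have density at least $2$, and non-flat ancient limits have Gaussian area at least $2$ at $-\infty$.

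**Proposition 5.1.** *Consider a graded sequence which is smooth and graded up to time $t_j$, and exact in $B(X_j,R_j)$. Suppose that $L^j[r_j]$ converges to two graded planes with $\delta=\theta_2-\theta_1\in(0,\pi)$. Suppose also that the flows, rescaled about $(X_j,t_j)$ at a scale $o(r_j)$, converge smoothly to a non-flat ancient flow.*

*Then $P_1\cap P_2$ is a line, and the limit is a dilated congruent copy of $\Sigma_\delta$ with blow-down $P_1\cup P_2$.*

*Proof.* The limit is exact and has entropy $2$. It is connected, since otherwise each component would be flat. Apply Theorem 4.3 at scales $s_j$ approximating a blow-down. Every blow-down then consists of two planes with angles $\theta_1,\theta_2$ and intersection $P_1\cap P_2$. The monotonicity formula gives $\theta_1\le\theta\le\theta_2$, so the limit is almost calibrated.

Consider an exact, almost calibrated ancient flow with bounded area ratios, whose blow-down is a pair of planes with different angles. If the planes are transverse, the flow is a union of planes [LLS, Proposition 4.1]. If they meet along a line, it is a translator [LSS1, Theorem 1.1]. So $P_1\cap P_2$ is a line, every blow-down equals $P_1\cup P_2$, and the limit translates with some velocity $V\neq0$.

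Since $\theta+JV\cdot X$ is constant, both planes are orthogonal to $JV$, so they contain $V$. Proposition A.1 now applies. $\square$

### 5.2. The initial surface

Fix $\delta\in I$ and a large number $\Lambda$. We modify $\Sigma$ in two places.

*The bump.* For $f_0\in C_c^\infty((0,\infty)\times\mathbb R)$, put
$$U(\hat q,\hat t)=(e^{\hat t\Delta}\partial_2f_0)(0,\hat q).$$
Choose $f_0$ with $U(0,1)=2\delta$. Near $q=\Lambda^2$, one sheet of $\Sigma$ is a gradient graph over $P_+$, with coordinates $(\xi_+,q)$. Add $\Lambda f_0(\xi_+/\Lambda,(q-\Lambda^2)/\Lambda)$ to its potential. This changes $p$ by $\partial_2f_0$ and the slope by $O(1/\Lambda)$. The surface stays embedded, because the bump is at distance at least $c\Lambda$ from the other sheet.

*The end.* Put $\xi=\operatorname{Re}z_1$ and $(q,\xi)=r(\cos2\alpha,\sin2\alpha)$, with $\alpha\in\mathbb R/2\pi\mathbb Z$. For large $r$, $\Sigma$ is the graph of $\nabla f_\Sigma$ over this double cover. The function $f_\Sigma$ is odd under $\alpha\mapsto\alpha+\pi$, and it has bounded Hessian. Its gradient is $(-\theta(v),u\operatorname{Im}w(v))$. This has length at least $c$, and its components have the signs of $(-\cos\alpha,\sin\alpha)$. The same signs occur in
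$$\nabla(-r^2\cos3\alpha)=\tfrac r4\,(-7\cos\alpha-\cos5\alpha,\ 7\sin\alpha-\sin5\alpha).$$

Put $\nu=\Lambda^{-10}$ and $R=\Lambda^{20}$. Replace $f_\Sigma$ by $f=\chi(r)f_\Sigma-g(r)\cos3\alpha$, where $\chi$ and $g$ are chosen in the following order.

- $g/r^2$ rises from $0$ to $\nu$ on $[\Lambda^4,2\Lambda^4]$.
- Beyond $r=R^2$, $\chi$ falls from $1$ to $0$, with $|r^k\chi^{(k)}|\le\nu^2$ for $1\le k\le3$.
- Further out, $g/r^2$ rises slowly in $\log r$ from $\nu$ to $1$.

The agreement of signs gives $|\nabla f|\ge c\nu r$ for $r\ge2\Lambda^4$, and $|\nabla f|\ge\frac12|\nabla f_\Sigma|$ for $r\le R^2$. The two sheets have vertical distance $2|\nabla f|$, so the surface is embedded.

The end is now a fixed cone. By the sign pattern, its link is isotopic to $\alpha\mapsto(e^{2i\alpha},-e^{-i\alpha})$, which is unknotted. The link bounds an embedded Lagrangian disc, so it has Thurston–Bennequin number $-1$ and rotation number $0$ [C]. It is therefore Legendrian isotopic to the link of $\mathbb R^2$ [EF], and a Legendrian isotopy yields an embedded Lagrangian concordance [C].

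Attach a fixed such concordance at a very large scale. We obtain an embedded Lagrangian plane $\Sigma^\Lambda$ which equals $\mathbb R^2$ outside a compact set. By Eliashberg–Polterovich [EP], every such plane is the image of $\mathbb R^2$ under a compactly supported Hamiltonian isotopy.

The area ratios and curvature of $\Sigma^\Lambda$ are bounded independently of $\Lambda$. Every ball of radius $\Lambda^2$ centred on $\Sigma^\Lambda\setminus B(0,R)$ meets the surface in a single graph with $|A|\le\Lambda^{-2}$.

**Lemma 5.2.** *Let $\Lambda_j\to\infty$ and $0<r_j\le2\Lambda_j$. If $r_j^{-1}(\Sigma^{\Lambda_j}-X_j)$ has Gaussian area at least $2-o(1)$, then $|X_j|\le2R$ and these surfaces converge to the graded planes $(P_\pm,\pm\delta/2)$.*

*Proof.* It suffices to show that any limit either has Gaussian area less than $2$, or consists of translates of $P_+$ and $P_-$. If $|X_j|\ge2R$, the limit has at most one sheet.

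Suppose that $\Lambda^4/2\le|X_j|\le2R$. The curvature is $O(\Lambda^{-2})$, so the limit has at most two flat sheets. Both are present only if $|\nabla f_\Sigma|=O(\Lambda)$. Since $\operatorname{Im}w\ge b$, this forces $u=O(\Lambda)$ and hence $|v|\to\infty$. The tangent planes then tend to $P_\pm$.

Suppose that $|X_j|\le\Lambda^4/2$, and put $\ell_j^2=1+\max(-q(X_j),0)$. If $r_j/\ell_j\to\infty$ or $q(X_j)\to+\infty$, then the parts $\{\pm v>0\}$ each converge to a translate of $P_\pm$, or disappear. Otherwise the limit is empty, a plane, or a translated dilate of $\Sigma$ or $\Gamma\times\mathbb R$. $\square$

### 5.3. Proof of Theorem 1.2

Let $\Lambda=\Lambda_j\to\infty$. Take a Darboux chart in which $N=\mathbb R^2$ and the Kähler structure is standard at the origin. Dilate $M$ so much that the chart is Euclidean, up to a $C^4$ error $\Lambda^{-100}$, on a ball containing the support of the isotopy above. Replace $\mathbb R^2$ by $\Sigma^\Lambda$ to obtain $N_j$.

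Let $L^j_0$ be any Lagrangian within $C^4$-distance $\Lambda^{-100}$ of $N_j$, and let $T_j$ be its first singular time. Lemma 5.2 holds equally for $L_0^j$. It suffices to prove the conclusion for large $j$ along every such sequence. We regard $z_1,q,p$ as linear functions on the ambient Euclidean space, and consider only times $t\le2\Lambda^2$.

By pseudolocality, $|A|\le C\Lambda^{-2}$ outside $B(0,2R)$, so points there move a bounded distance. Hence the part of the flow in $B(0,5R)$ is parametrised by a subset of the fixed disc $\{r\le10R\}$, which stays in the chart. On this disc the flow is exact and $\theta$ has a real lift. The lift is bounded on the boundary by interior estimates, and inside by the maximum principle. So the results of Section 4 apply.

Lemma 5.2, the monotonicity formula and Theorem 4.3 give the following.

**Claim 1.** *If $L^j[s_j]$, centred at $(X_j,t_j)$, has Gaussian area at least $2-o(1)$, then $L^j[r_j]\to(P_\pm,\pm\delta/2)$ whenever $s_j\le r_j\le\sqrt{t_j}$.*

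We now suppose that $T_j>2\Lambda^2$ along a subsequence, and derive a contradiction. By (2.5), $|p|\le C$ in $B(0,2\Lambda^3)$.

On bounded subsets of spacetime, the flows converge smoothly to $\Sigma_t$. Indeed, unbounded curvature would give, by point selection, a non-flat ancient limit. This would produce a Gaussian area of $\Sigma$ at least $2$. On the smooth limit, $\theta+p$ solves the heat equation and vanishes initially, so it vanishes identically.

**Claim 2.** *Let $X_j$ be a critical point of $q$ on $L^j_{t_j}$, with $|X_j|\le10\Lambda^2$ and $t_j\to\infty$. For large $j$ it is nondegenerate, $z_1(X_j)=o(\Lambda)$ and $H\cdot e_q\ne0$. Moreover, $\mu_j=1/(H\cdot e_q)$ satisfies*
$$\mu_j=1-\delta^{-1}U\Big(\frac{q(X_j)-\Lambda^2}\Lambda,\frac{t_j}{\Lambda^2}\Big)+o(1).\tag{5.1}$$

Let $\lambda_j\le t_j^{1/4}$ be the largest radius such that $|A|\le1/\lambda_j$ on the backward parabolic ball of that radius about $(X_j,t_j)$. The tangent plane at $X_j$ is Lagrangian and orthogonal to $e_q$, so it almost contains $e_p$. As $p$ is bounded, so is $\lambda_j$.

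Rescale at the scale $\lambda_j$. If the curvature were unbounded on a compact set, point selection would give a centre at bounded distance to which Claim 1 applies. An earlier slice would then converge to a translate of $P_+\cup P_-$, on which $p$ is constant. By (2.5), $p$ would stay constant in the limit, contradicting the tangent plane at $X_j$.

So there is a smooth ancient limit, which is non-flat by the choice of $\lambda_j$. By Claim 1 and Proposition 5.1, it is a translated dilate of $\Sigma$ or $-\Sigma$. This proves all assertions except (5.1).

Let $\hat p$ be $p$ cut off at radius $\Lambda^3$, without rescaling its values. Consider the rescaled flow about $(X_j,t_j)$, from the scale $\sqrt{t_j}$ to a scale $s_j$, where $s_j/\lambda_j\to\infty$ slowly. Then $\hat p$ is bounded, and $|(\partial_\tau-\mathcal L)\hat p|\le C\Lambda^{-1}e^{-\tau}$. Hence $\int\langle|\nabla\hat p|^2\rangle\le C$, and
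$$\tfrac d{d\tau}\langle\theta\hat p\rangle=-2\langle\nabla\theta\cdot\nabla\hat p\rangle+O(D+\epsilon+\Lambda^{-1}e^{-\tau}).$$
By Theorem 4.3, the total change of $\langle\theta\hat p\rangle$ is $o(1)$.

At the small scale, $p+\mu_j\theta$ is constant up to $o(1)$, so $\langle\theta\hat p\rangle=-\mu_j\delta^2/2+o(1)$. At the initial time, $p+\theta$ vanishes except on the bump. There it equals $\partial_2f_0+o(1)$, and $\theta=\delta/2+o(1)$. So initially $\langle\theta\hat p\rangle=-\delta^2/2+\delta U/2+o(1)$. This proves (5.1).

**Claim 3.** *$T_j\le2\Lambda^2$ for large $j$.*

By the convergence to $\Sigma_t$ and Claim 2, the initial tip continues as a smooth curve of critical points as long as $q\le\Lambda^2$ and $t\le2\Lambda^2$. Along it, $dq/dt=H\cdot e_q$ is continuous and never zero. So $dt/dq=\mu>0$.

Since $|U(\hat q,\hat t)|\le Ce^{-c\hat q^2}$ for $\hat t\le2$, integrating (5.1) gives $t=q+o(\Lambda^2)$. The tip therefore reaches $q=\Lambda^2$ at time $(1+o(1))\Lambda^2$. There (5.1) gives $\mu=-1+o(1)$, a contradiction. This proves Claim 3.

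Finally, let $X_j$ be any singular point at time $T_j$. Its density is at least $2$. Apply Claim 1 at a scale so small that the slice is within $1/j$ of a tangent flow. For large $j$, this tangent flow consists of two graded planes whose angles differ by a number in $I$.

Fix such a $j$. Point selection near $(X_j,T_j)$ gives a non-flat smooth ancient limit. By Proposition 5.1, the two planes meet along a line and the limit is a Joyce–Lee–Tsui translator with that angle. Theorem 4.3 then shows that all tangent flows at the point coincide. $\square$

## Appendix A. Identification of the translator

Translators with a two-plane blow-down are the subject of the recent preprint [T]. We give a direct proof of the case used above, and claim no novelty for the statement.

**Proposition A.1.** *Let $L\subset\mathbb C^2$ be a connected, properly immersed, exact translator with bounded area ratios, $\theta=-p$ and $|\theta|\le\delta/2<\pi/2$. If the blow-down of $L+te_q$ is $(P_\pm,\pm\delta/2)$, then $L$ is a translate of $\Sigma_\delta$.*

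*Proof.* Put $\mathcal D=\Delta+\nabla q\cdot\nabla$. Then $\mathcal Dz_1=\mathcal D\theta=0$ and $\mathcal Dq=1$. The strong maximum principle gives $|\theta|<\delta/2$.

**1. Separate the sheets.** On $\{q\ge0\}$ put $\varrho^2=|z_1|^2+q$. Fix $\eta>0$, and call a point *good* if $\varrho$ is large and $|z_1|\ge\eta\varrho$.

Apply White's theorem to the blow-down, away from its double line and up to time $0$. The good points lie on graphs $z_1=e^{\pm i\delta/2}(\xi+ih)$ over $P_\pm$, with
$$h=o(\varrho),\qquad h_\xi=o(1),\qquad h_q=p_\xi=o(1/\varrho),\qquad\theta=\pm\delta/2+o(1).$$
Let $\beta$ be a primitive of $\frac12\operatorname{Im}(\bar z_1dz_1)-p\,dq$. Integrating along the paths $\sigma\mapsto(\sigma\xi,\sigma^2q)$ gives $\beta=\pm\delta q/2+o(\varrho^2)$ at good points.

Since $L$ is almost calibrated, intrinsic balls of radius $r$ have area at least $cr^2$ [N1, §7]. Take a point with $|z_1|\le\varrho/2$ and $\varrho$ large, and a small constant $\gamma$. The points within distance $\gamma\varrho$ which are not good have area at most $C\eta\gamma\varrho^2$. So for $\eta\ll\gamma$ there is a good point within intrinsic distance $\gamma\varrho$.

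There cannot be good points of both signs within intrinsic distance $2\gamma\varrho$. Their values of $\beta$ would differ by at least $\delta\varrho^2/2$, and also by at most $C\gamma\varrho^2$. Thus each point has a well-defined, locally constant sign, and $L\cap\{q>q_0\}$ splits into two open sets $L^\pm$.

Each $L^\pm$ blows down to $P_\pm$ with multiplicity one. By White's theorem, after increasing $q_0$, it is a graph over a half-plane, with bounded curvature and with $\theta\to\pm\delta/2$ at infinity.

**2. Obtain exponential decay.** Since $\mathcal De^{-q}\le0$, the maximum principle gives $\delta/2\mp\theta\le Ce^{-q}$ on $L^\pm$. Interior estimates give $|\nabla\theta|\le Ce^{-q}$. The Lagrangian condition and the formula for the angle of a graph then give $|\nabla h|\le Ce^{-q}$. So $h$ tends to a constant on each sheet. After translating $z_1$, both constants vanish, and
$$\operatorname{Im}(e^{-i\theta}z_1)=O(e^{-q}(1+|z_1|)).$$

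**3. Construct a subsolution.** Regard the expander $w$, of any angle $\delta'\ge\delta$, as a function of $\theta$. Then $w_\theta=e^{i\theta}/\kappa$ and $w_{\theta\theta}=w/\kappa^2$.

In an orthonormal frame of $L$, if $dz_2=(A,B)$ then $dz_1=e^{i\theta}(\bar B,-\bar A)$. Hence $\nabla\theta\cdot\nabla z_1\in e^{i\theta}\mathbb R$. It follows that
$$Z_{\delta'}=\operatorname{Im}(\overline{w(\theta)}z_1)=s\operatorname{Im}(e^{-i\theta}z_1)-\kappa\operatorname{Re}(e^{-i\theta}z_1)$$
satisfies $\mathcal DZ_{\delta'}=\kappa^{-2}|\nabla\theta|^2Z_{\delta'}$. So $Z_{\delta'}^2$ is a subsolution of the heat equation on $L+te_q$.

The function $\kappa$ is concave in $\theta$, and $|(\kappa^2)_\theta|=2\kappa|s|\le C$. Thus
$$c(\delta'/2-|\theta|)\le\kappa\le C(\delta'/2-|\theta|)^{1/2}.$$
Take $\delta'=\delta+e^t$ with $t\to-\infty$. Then $|w|^2\le C|t|$ on $L$, and $|Z_{\delta'}|\le Ce^{t/4}(1+|z_1|)$ on $L\cap\{q\ge|t|/2\}$. The rest of $L+te_q$ has exponentially small Gaussian weight from any fixed centre at time $0$. The monotonicity formula now gives $Z_\delta\equiv0$.

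**4. Integrate.** We have shown that $z_1=uw(\theta)$ for a smooth real function $u$. Put $q_1=q+\frac12(u^2-|w|^2)$. The Lagrangian condition becomes $dq_1\wedge d\theta=0$, and the condition that the angle is $\theta$ becomes $dq_1\wedge du=0$. Since $(u,\theta,q_1)$ is an immersion, $dq_1=0$. So the complete surface $L$ covers a translate of the simply connected surface $\Sigma_\delta$. $\square$

## References

[AV] S. Angenent and J. J. L. Velázquez, Asymptotic shape of cusp singularities in curve shortening, *Duke Math. J.* 77 (1995).

[C] B. Chantraine, Lagrangian concordance of Legendrian knots, *Algebr. Geom. Topol.* 10 (2010).

[CL] I. Castro and A. M. Lerma, Translating solitons for Lagrangian mean curvature flow in complex Euclidean plane, arXiv:1007.1886.

[CY] B.-L. Chen and L. Yin, Uniqueness and pseudolocality theorems of the mean curvature flow, *Comm. Anal. Geom.* 15 (2007).

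[E] K. Ecker, Logarithmic Sobolev inequalities on submanifolds of Euclidean space, *J. Reine Angew. Math.* 522 (2000).

[EF] Y. Eliashberg and M. Fraser, Topologically trivial Legendrian knots, *J. Symplectic Geom.* 7 (2009).

[EP] Y. Eliashberg and L. Polterovich, Local Lagrangian 2-knots are trivial, *Ann. of Math.* 144 (1996).

[FKW] N. Fujihara, T. Kajigaya and A. Wood, Convergence of cohomogeneity-one Lagrangian mean curvature flow in positive Kähler–Einstein manifolds, arXiv:2609.23627.

[H] G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, *J. Differential Geom.* 31 (1990).

[J] D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow, *EMS Surv. Math. Sci.* 2 (2015).

[JLT] D. Joyce, Y.-I. Lee and M.-P. Tsui, Self-similar solutions and translating solitons for Lagrangian mean curvature flow, *J. Differential Geom.* 84 (2010).

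[LLS] B. Lambert, J. D. Lotay and F. Schulze, Ancient solutions in Lagrangian mean curvature flow, arXiv:1901.05383.

[LSS1] J. D. Lotay, F. Schulze and G. Székelyhidi, Ancient solutions and translators of Lagrangian mean curvature flow, *Publ. Math. IHÉS* 140 (2024).

[LSS2] J. D. Lotay, F. Schulze and G. Székelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces, arXiv:2208.11054.

[N1] A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, *Invent. Math.* 168 (2007).

[N2] A. Neves, Finite time singularities for Lagrangian mean curvature flow, *Ann. of Math.* 177 (2013).

[Si] L. Simon, *Lectures on Geometric Measure Theory*, Australian National University, 1983.

[Sm] K. Smoczyk, A canonical way to deform a Lagrangian submanifold, arXiv:dg-ga/9605005.

[SS] A. Savas-Halilaj and K. Smoczyk, Lagrangian mean curvature flow of Whitney spheres, *Geom. Topol.* 23 (2019).

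[Sz] G. Székelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.

[T] *Classification of Lagrangian translators with a two-plane blow-down*, arXiv:2612.14309.

[TY] R. P. Thomas and S.-T. Yau, Special Lagrangians, stable bundles and mean curvature flow, *Comm. Anal. Geom.* 10 (2002).

[W] B. White, A local regularity theorem for mean curvature flow, *Ann. of Math.* 161 (2005).
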